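\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Nonradial solutions of the Yang--Mills--Higgs equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $SU(2)$ Yang--Mills--Higgs equations in $\R^3$ with an arbitrary Higgs coupling $\lambda>0$. We show that every integer is the monopole number of infinitely many smooth finite energy solutions, and that their energies are unbounded. Taubes proved this in 1985 for $\lambda=0$. Our solutions minimize the energy in the axially symmetric classes where multimonopoles, monopole--antimonopole chains and vortex rings have been found numerically. The proof combines a profile decomposition along the symmetry axis with an identity showing that any two profiles of nonzero winding number attract. The same method gives infinitely many static finite energy solutions of the Weinberg--Salam model for every positive Higgs mass and every mixing angle in $(0,\pi/2)$.
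\end{abstract}
\maketitle

\section*{Introduction}
\setcounter{section}{1}

We look for solutions $u=(A,\Phi)$ of the Yang--Mills--Higgs equations
\begin{equation}\label{eq}
\left\{
\begin{array}{ll}
\sum_j D_jF_{jk}=\Phi\times D_k\Phi&\quad\hbox{in }\R^3,\ k=1,2,3,\\[1mm]
\sum_j D_jD_j\Phi=\frac{\lambda}{2}(|\Phi|^2-1)\Phi&\quad\hbox{in }\R^3,
\end{array}
\right.
\end{equation}
with finite energy
\begin{equation}\label{eq:J}
J(u)=\frac12\int_{\R^3}|F|^2+|D\Phi|^2+\frac{\lambda}{4}(1-|\Phi|^2)^2\,dx.
\end{equation}
Here $\mathfrak{su}(2)$ is identified with $(\R^3,\times)$, the connection $A=\sum_jA_j\,dx_j$ and the Higgs field $\Phi$ take values in $\R^3$, and
$$D_j=\partial_j+A_j\times,\qquad F_{jk}=\partial_jA_k-\partial_kA_j+A_j\times A_k,\qquad |F|^2=\sum_{j<k}|F_{jk}|^2.$$
The degree $N$ of $\Phi/|\Phi|$ on large spheres is called the {\em monopole number}.

The system \eqref{eq} is the basic model of magnetic monopoles. Its radial solution with $N=\pm1$ is due to 't~Hooft \cite{tHooft} and Polyakov \cite{Polyakov}; see \cite{TFS} for an existence proof. In the limit $\lambda=0$ the first order Bogomolny equation provides solutions for every $N$ \cite{JT}, and Taubes \cite{Taubes82,Taubes85} proved that for every $N$ there are solutions of arbitrarily large energy. For $\lambda>0$ there is no first order reduction, and distant monopoles of equal charge repel. Sibner and Talvacchia \cite{ST} obtained a nontrivial solution with $N=0$. Further axially symmetric solutions, labelled by two integers $(m,n)$, were computed in \cite{KKT,KK,KKS}. To our knowledge, for $\lambda>0$ it has remained open whether there is any solution with $|N|\geq2$, and whether the multiplicity theorem of Taubes holds. We answer both questions.

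\begin{Th}\label{Th1}
Let $\lambda>0$ and $N\in\Z$. Then \eqref{eq} has a sequence $(u_k)$ of smooth finite energy solutions with monopole number $N$ such that $J(u_k)\to\infty$.
\end{Th}

For $|N|\geq 2$ these solutions are necessarily nonradial \cite{WG}. To describe them, fix $\lambda>0$ and an integer $n\geq1$. Let $R_t$ be the rotation by the angle $t$ about the $x_3$-axis and let $\tau(x_1,x_2,x_3)=(x_1,-x_2,x_3)$. These maps generate the group $\cO(2)$, which we represent in $SO(3)$ by $T_{R_t}=R_{nt}$ and $T_\tau=\mathrm{diag}(-1,1,-1)$. A pair $(A,\Phi)$ is {\em symmetric} if
\begin{equation}\label{eq:sym}
\gamma^*A=T_\gamma A,\qquad \Phi(\gamma x)=\det(\gamma)\,T_\gamma\Phi(x)\qquad\hbox{for all }\gamma\in\cO(2).
\end{equation}
Let $\cC$ be the set of smooth symmetric pairs with $J(u)<\infty$ and
$$\|D\Phi\|_*:=\sup_{x\in\R^3}\|D\Phi\|_{L^6(B(x,1))}<\infty.$$
For $u\in\cC$, the Kato inequality $|\nabla|\Phi||\leq|D\Phi|$ and the Morrey inequality show that $|\Phi|$ is uniformly continuous. Hence $|\Phi|\to1$ at infinity.

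On the half-plane $\{x_1\geq0,\,x_2=0\}$ the second component of $\Phi$ vanishes, and $\psi:=\Phi^3+i\Phi^1$ is real on the axis. Along a large half-circle, run from the north pole to the south pole, $\arg\psi$ therefore increases by $\pi\mu(u)$ for an integer $\mu(u)$, which we call the {\em winding number}. We set
$$\cM_m:=\{u\in\cC:\mu(u)=m\},\qquad c_m:=\inf_{\cM_m}J.$$

\begin{Th}\label{Th2}
Let $\lambda>0$ and $n\geq1$. For every $m\geq1$ there is a solution $u\in\cM_m$ of \eqref{eq} with $J(u)=c_m$. Its monopole number is $\pm n$ if $m$ is odd and $0$ if $m$ is even. Moreover
\begin{equation}\label{eq:levels}
c_{m+m'}<c_m+c_{m'}\quad\hbox{for }m,m'\geq1,\qquad \lim_{m\to\infty}c_m=\infty.
\end{equation}
\end{Th}

Our last result concerns the bosonic sector of the Weinberg--Salam model. Now $A$ takes values in $\mathfrak u(2)$ and $\Phi$ in $\C^2$, with $D=d+A$ and $F=dA+A\wedge A$. In suitable units the energy is again \eqref{eq:J}, where the norm on $\mathfrak u(2)$ is
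$$|i(y_0+y\cdot\sigma)|^2=\beta y_0^2+\alpha|y|^2,\qquad \alpha=\sin^2\theta_W,\quad\beta=\cos^2\theta_W.$$
Here $\sigma$ stands for the Pauli matrices and $\theta_W$ is the mixing angle. Let $T_{R_t}=\mathrm{diag}(1,e^{int})$ and let $T_\tau$ be the complex conjugation. In this model a pair is symmetric if $\gamma^*A=T_\gamma AT_\gamma^{-1}$ and $\Phi(\gamma x)=T_\gamma\Phi(x)$. Then $\Phi$ is real on the half-plane, and we define $\cC$, $\cM_m$ and $c_m$ as before with $\psi:=\Phi^1+i\Phi^2$.

\begin{Th}\label{Th3}
Let $\lambda>0$, $0<\theta_W<\pi/2$ and $n\geq1$. For every $m\geq1$ the static Weinberg--Salam equations have a solution $u\in\cM_m$ with $J(u)=c_m$, and \eqref{eq:levels} holds. In particular there are infinitely many gauge inequivalent smooth solutions of finite energy.
\end{Th}

Static solutions of this model, called sphalerons, were predicted by Manton \cite{Manton83} and by Klinkhamer and Manton \cite{KM}. In the limit $\theta_W=0$ there is a radial one \cite{Burzlaff}. For $\theta_W>0$ the radial ansatz is not consistent, and we are aware only of formal expansions and numerical solutions. The computations cover $(m,n)=(1,1)$ \cite{KKB}, $(m,n)=(2,1)$ \cite{Klinkhamer} and higher values \cite{KKL}. We do not determine the zero sets or the Morse indices of our solutions, and we do not claim that $c_1$ is the minimax level of \cite{Manton83}.

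Our profile decomposition adapts the one with which Mederski \cite[Theorem 1.2]{Mederski} found nonradial solutions of scalar field equations. He minimizes on a constraint inside a class with a partial rotational symmetry, twisted by a sign as in \cite{BW}. In such a class compactness can be lost only along the axis. He splits a minimizing sequence into profiles along the axis and shows that each profile solves an equation, hence satisfies a scaling identity of its own. He then distributes the constraint among the profiles and uses these identities to find a profile that gives a minimizer; see \cite[Sections 3 and 4.2]{Mederski}.

Here the constraint is the winding number. The main difficulty is that no dilation can return a profile to $\cM_m$, so we must show that one profile carries all of $m$. The reduced fields can be multiplied, and winding numbers add under this product. We use the identity obtained by scaling the azimuthal part of the connection. It shows that the product of two profiles at a large distance $R$ has energy lower than the sum of their energies by at least $cR^{-3}$; see Proposition \ref{prop:bind}. No multipole expansion is needed, and charged and neutral profiles are treated together.

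Several tools come from earlier work. The axial ansatz goes back to \cite{Manton78,RR}, and equivariant variational methods in gauge theory to \cite{SSU,Parker}. Strict subadditivity as a compactness criterion is due to Lions \cite{Lions}. Taubes \cite{Taubes82} used the attraction between a monopole and an antimonopole to prevent splitting. Our product is modelled on the usual superposition of abelian vortices, and the passage to $\R^5$ in Lemma \ref{lem:virial} is Ni's device for vortex rings \cite{Ni}.

Section \ref{sec:setting} contains the reduction to a half-plane and the choice of a gauge. The profile decomposition is proved in Section \ref{sec:profiles}, and the theorems in Section \ref{sec:proofs}. The Weinberg--Salam model appears only in Subsection \ref{sec:EW}. Constants may always depend on $\lambda$, $n$ and $\theta_W$.

\section{Variational setting in the symmetric class}\label{sec:setting}

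Let $(r,\vp,z)$ be cylindrical coordinates, $\Pi:=\{(r,z):r>0\}$ and
$$\be_1=(\cos n\vp,\sin n\vp,0),\quad \be_2=(-\sin n\vp,\cos n\vp,0),\quad \be_3=(0,0,1).$$
Condition \eqref{eq:sym} means that
\begin{equation}\label{eq:ansatz}
\begin{aligned}
\Phi&=\im\psi\,\be_1+\re\psi\,\be_3,\\
A&=(a_r\,dr+a_z\,dz)\,\be_2+n\big(\im\eta\,\be_1+(\re\eta-1)\,\be_3\big)\,d\vp
\end{aligned}
\end{equation}
for some $a=(a_r,a_z):\Pi\to\R^2$ and $\eta,\psi:\Pi\to\C$. We also write $u=(a,\eta,\psi)$. For functions on $\Pi$, the symbols $\nabla$ and $\dv$ refer to the flat variables $(r,z)$. Put
$$b:=\partial_ra_z-\partial_za_r,\qquad \nabla_a:=\nabla+ia,\qquad \eta\times\psi:=\im(\bar\eta\psi).$$
If we identify $\be_3$ with $1$ and $\be_1$ with $i$, then $\be_2\times$ becomes the multiplication by $i$. Therefore
$$F_{rz}=b\,\be_2,\quad (F_{r\vp},F_{z\vp})=n\nabla_a\eta,\quad (D_r\Phi,D_z\Phi)=\nabla_a\psi,\quad |D_\vp\Phi|=n|\eta\times\psi|.$$
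Hence $J(u)=\pi\int_\Pi\cE(u)\,r\,dr\,dz$, where
\begin{equation}\label{eq:density}
\cE(u)=b^2+|\nabla_a\psi|^2+\frac\lambda4(1-|\psi|^2)^2+\frac{n^2}{r^2}\rho,\qquad \rho:=|\nabla_a\eta|^2+(\eta\times\psi)^2.
\end{equation}

Let $\cS$ be the algebra of real smooth functions of $(r^2,z)$, and let $\xi=x_1+ix_2$. Recall that a smooth function with $f\circ R_t=e^{ilt}f$, $l\geq0$, has the form $\xi^lp$ with $p\in\cS+i\cS$. Thus the smooth $1$-forms of weight $n$ are $p_1\xi^{n-1}d\xi+p_2\xi^{n+1}d\bar\xi+p_3\xi^ndz$ with $p_j\in\cS+i\cS$. Comparing this with
$$A^1+iA^2=e^{in\vp}(ia_r\,dr+ia_z\,dz+n\im\eta\,d\vp),$$
we see that \eqref{eq:ansatz} is smooth in $\R^3$ if and only if
\begin{equation}\label{eq:smooth}
\re\psi\in\cS,\quad \re\eta-1\in r^2\cS,\quad \im\psi,\,\im\eta,\,a_z\in r^n\cS,\quad ra_r+n\im\eta\in r^{n+2}\cS.
\end{equation}

Let $\cP:=\{u\in\cC:|\eta|\leq1,\ |\psi|\leq1\}$. We define a product and the axial translations by
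$$u_1*u_2:=(a_1+a_2,\,\eta_1\eta_2,\,\psi_1\psi_2),\qquad u^R:=u(\cdot-R\be_3).$$

\begin{Lem}\label{lem:product}
(a) For every $m\in\Z$ the set $\cM_m$ is nonempty. Its elements have monopole number $\pm n$ if $m$ is odd and $0$ if $m$ is even.\\
(b) If $u_1,u_2\in\cP$, then $u_1*u_2\in\cP$, $\mu(u_1*u_2)=\mu(u_1)+\mu(u_2)$ and
$$\limsup_{R\to\infty}J(u_1*u_2^R)\leq J(u_1)+J(u_2).$$
\end{Lem}
\begin{proof}
(a) Let $\Theta$ be a smooth function of the polar angle, equal to $0$ near the north pole and to $m\pi$ near the south pole. Take $\psi=e^{i\Theta}$, $a=-\nabla\Theta$ and $\eta=e^{i\Theta}\cos\Theta$. Near the axis and away from the origin, $A=0$ and $\Phi=\pm\be_3$. Multiply $(A,\Phi)$ by a smooth radial function that vanishes near $0$ and equals $1$ outside $B(0,1)$. Outside this ball $|\Phi|=1$, $D\Phi=0$ and $|F|\leq C|x|^{-2}$. So we obtain an element of $\cM_m$.

For any $u\in\cM_m$ write $\psi=|\psi|e^{i\Theta}$ on a large half-circle, parametrized by the polar angle. The degree of $\sin\Theta\,\be_1+\cos\Theta\,\be_3$ is $\frac n2(\cos\Theta(0)-\cos\Theta(\pi))$, which gives the claim.

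(b) The conditions \eqref{eq:smooth} are preserved by the product. For the last one, note that $\im(\eta_1\eta_2)-\im\eta_1-\im\eta_2\in r^{n+2}\cS$. The function $\cE(u)^{1/2}$ is the length of the vector
$$\Big(|b|,\ |\nabla_a\psi|,\ \tfrac{\sqrt\lambda}2(1-|\psi|^2),\ \tfrac nr|\nabla_a\eta|,\ \tfrac nr|\eta\times\psi|\Big).$$
Since $|\eta_j|,|\psi_j|\leq1$, each entry for $u_1*u_2$ is at most the sum of the corresponding entries for $u_1$ and $u_2$. Thus $u_1*u_2\in\cP$ and
$$J(u_1*u_2^R)\leq J(u_1)+J(u_2)+\int_{\R^3}\cE(u_1)^{1/2}\cE(u_2^R)^{1/2}\,dx.$$
The last integral tends to $0$. Winding numbers add because arguments add.
\end{proof}

A map $g$ with values in $SO(3)$ acts by $g\cdot(A,\Phi)=(gAg^{-1}-dg\,g^{-1},g\Phi)$, where a vector $y$ is identified with the matrix $y\times$. If $A''=h\cdot A'$, then
\begin{equation}\label{eq:trans}
dh=hA'-A''h.
\end{equation}
We use the following theorem of Uhlenbeck \cite{Uhlenbeck}, valid for any compact gauge group. There are $\eps_0,C>0$ such that if $B\subset\R^3$ is a ball of radius $\delta$, $A\in H^1(B)$ and $\delta\int_B|F|^2\leq\eps_0$, then for some $g\in H^2(B)$ the connection $A'=g\cdot A$ satisfies
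\begin{equation}\label{eq:Coulomb}
\sum_j\partial_jA'_j=0,\qquad A'\cdot\nu|_{\partial B}=0,\qquad \delta^{-1}\|A'\|_{L^2(B)}+\|\nabla A'\|_{L^2(B)}\leq C\|F\|_{L^2(B)}.
\end{equation}
If $A$ is smooth, then $g$ is smooth in the open ball by elliptic regularity.

After decreasing $\eps_0$, the map $g$ is unique up to a constant left factor. Indeed, suppose that $A'$ and $A''=h\cdot A'$ both satisfy \eqref{eq:Coulomb}, and let $\bar h$ be the mean of $h$. Then
$$\int_B|dh|^2=\int_B\langle dh,(h-\bar h)A'-A''(h-\bar h)\rangle\leq C\big(\|A'\|_{L^3}+\|A''\|_{L^3}\big)\int_B|dh|^2,$$
and both $L^3$-norms are at most $C\sqrt{\eps_0}$.

If $J(u)\leq E$, then \eqref{eq:Coulomb} is available on every ball of a fixed radius $\delta=\delta(E)$. In this gauge $\Phi$ is also bounded in $H^1(B)$ in terms of $E$. Indeed, $|\Phi|$ is bounded in $H^1(B)\subset L^6(B)$ by the Kato inequality and the potential term, and $\nabla\Phi=D\Phi-A\times\Phi$.

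We call $g=\exp(\chi\be_2)$ {\em admissible} if $\chi=\chi(r,z)$ is real and $\chi\be_2\in H^2_{loc}(\R^3)$. Then $\chi$ is continuous and vanishes on the axis, and
$$g\cdot(a,\eta,\psi)=(a-\nabla\chi,\,e^{i\chi}\eta,\,e^{i\chi}\psi).$$
The winding number makes sense whenever $\Phi$ is continuous, symmetric and nonzero outside a ball, and admissible maps preserve it.

\begin{Lem}\label{lem:gauge}
Let $u\in H^1_{loc}(\R^3)$ be symmetric with $J(u)\leq E$. There is an admissible $g$ such that
$$\|g\cdot u\|_{H^1(B(0,R))}\leq C(E,R)\quad\hbox{for all }R>0.$$
If $u$ is smooth, then so is $g$. If $u$ is a weak solution of \eqref{eq}, then $g\cdot u\in\cC$, $|\Phi|\leq1$, and $\cE(u)$ is bounded and tends to $0$ at infinity.
\end{Lem}
\begin{proof}
For $j\in\Z$ let $p_j=j\delta\be_3$ and $B_j=B(p_j,\delta)$. Let $g_j$ be the gauge \eqref{eq:Coulomb} on $B_j$ with $g_j(p_j)=I$. For $\gamma\in\cO(2)$ the map $T_\gamma^{-1}g_j(\gamma\,\cdot)T_\gamma$ has the same properties, so it equals $g_j$.

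On the half-plane $\vp=0$ the matrix $g_j$ therefore commutes with $T_\tau$, and by continuity it fixes $\be_2$. On the axis it also commutes with all $R_t$, so it equals $I$ there. Hence $g_j=\exp(\chi_j\be_2)$, where $\chi_j$ is continuous and vanishes on the axis. Taking local logarithms gives $\chi_j\be_2\in H^2_{loc}(B_j)$.

By \eqref{eq:trans}, the map $g_jg_{j+1}^{-1}$ is bounded in $H^2(B_j\cap B_{j+1})$, hence in $C^{1/2}$, in terms of $E$. So there is $\delta_1=\delta_1(E)\in(0,\delta/2)$ such that $|\chi_j-\chi_{j+1}|\leq1$ for $r<\delta_1$. On this part of $B_j\cap B_{j+1}$ the field $(\chi_j-\chi_{j+1})\be_2=\log(g_jg_{j+1}^{-1})$ is bounded in $H^2$.

Let $\zeta_j(z)=\zeta_0(z-j\delta)$ be a smooth partition of unity with $\zeta_0$ supported in $|z|\leq2\delta/3$, and put $\chi':=\sum_j\zeta_j\chi_j$. Then $\exp(\chi'\be_2)\cdot A$ is bounded in $H^1$ on bounded parts of the tube $\{r<\delta_1\}$.

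On $\Pi':=\{r>\delta_1/4\}$ we have $\|b\|_{L^2(\Pi')}\leq C(E)$. Let $a'$ be the divergence free field on $\R^2$ with curl $b\mathbf 1_{\Pi'}$, with $\nabla a'\in L^2$ and with mean zero on the unit disc. It is bounded in $H^1_{loc}(\R^2)$, and $a'=a-\nabla\chi''$ on $\Pi'$ for some $\chi''$.

Choose the additive constant so that $\chi'-\chi''$ has mean zero on $(\delta_1/4,\delta_1)\times(0,1)$. Then $\chi'-\chi''$ is bounded in $H^2$ on bounded parts of the strip $\delta_1/4<r<\delta_1$. Take a smooth $\zeta(r)$ equal to $1$ for $r\leq\delta_1/2$ and to $0$ for $r\geq3\delta_1/4$, and put $\chi:=\zeta\chi'+(1-\zeta)\chi''$. The map $g=\exp(\chi\be_2)$ gives the bound for $A$, and the bound for $\Phi$ follows as above. If $u$ is smooth, then so is every piece of $g$.

Now let $u$ be a weak solution. In the gauge \eqref{eq:Coulomb} the equations take the form $\Delta u=Q(u,\nabla u)$, where $Q$ is a polynomial with $|Q|\leq C(|u||\nabla u|+|u|^3+|u|)$. Thus $u\in W^{2,3/2}_{loc}$, then $u\in W^{2,q}_{loc}$ for $q<3$, and by iteration $u$ is smooth. On the concentric ball of half the radius, each derivative is bounded in terms of $E$.

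Likewise the Euler--Lagrange equations of \eqref{eq:density}, together with $\dv a'=0$, form a subcritical elliptic system in $\Pi'$. So $u$ is smooth in that gauge as well. By \eqref{eq:trans}, transition maps between smooth connections are smooth, hence $g\cdot u$ is smooth.

The uniform bounds show that $\cE(u)$ is bounded and Lipschitz in $\R^3$. Being integrable, it tends to $0$ at infinity. In particular $g\cdot u\in\cC$. Finally $\Delta|\Phi|^2\geq\lambda(|\Phi|^2-1)|\Phi|^2$, and the maximum principle gives $|\Phi|\leq1$.
\end{proof}

\section{Profile decomposition along the axis}\label{sec:profiles}

The winding number is not controlled directly by weak convergence in $H^1_{loc}$. We therefore improve the Higgs field first.

\begin{Lem}\label{lem:reg}
Let $u=(A,\Phi)\in\cM_m$ and $J(u)\leq E$. There is $u'=(A,\Phi')\in\cM_m$ such that $J(u')\leq J(u)$ and $\|D\Phi'\|_*\leq C(E)$.
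\end{Lem}
\begin{proof}
Minimize $J(A,\Phi+\phi)+\frac12\|\phi\|_{L^2}^2$ over all $\phi$ that have the symmetry of $\Phi$ and satisfy $\phi,D\phi\in L^2(\R^3)$. A minimizer exists by weak lower semicontinuity and Fatou's lemma. Put $\Phi':=\Phi+\phi$. Then $J(u')\leq J(u)$ and $\|\phi\|_{L^2}^2\leq2E$. Averaging test functions over $\cO(2)$, we obtain
$$\sum_jD_jD_j\Phi'=\frac\lambda2(|\Phi'|^2-1)\Phi'+\Phi'-\Phi.$$
Since $A$ and $\Phi$ are smooth, so is $\Phi'$.

On any ball of radius $\delta(E)$ pass to the gauge \eqref{eq:Coulomb}. There $A$ and $\Phi'$ are bounded in $H^1$, so $\Delta\Phi'+2\sum_jA_j\times\partial_j\Phi'$ is bounded in $L^2$. Interior estimates bound $\Phi'$ first in $W^{2,3/2}\subset W^{1,3}$ and then in $H^2$ on the ball of half the radius. Thus $\|D\Phi'\|_*\leq C(E)$.

Finally $\|D\phi\|_*<\infty$, so $|\phi|$ is uniformly continuous. As $\phi\in L^2$, it tends to $0$ at infinity, and hence $\mu(u')=\mu(u)$.
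\end{proof}

The next result is the counterpart of \cite[Corollaries 3.2 and 3.5]{Mederski}.

\begin{Prop}\label{prop:profiles}
Suppose that $(u_k)\subset\cC$ and that $J(u_k)$ and $\|D\Phi_k\|_*$ are bounded. Along a subsequence there are an integer $K\geq0$ and, for $1\leq l\leq K$, points $y_k^l$ on the axis, smooth admissible maps $g_k^l$ and symmetric pairs $\widetilde u_l\in H^1_{loc}(\R^3)$ with the following properties. We have $|y_k^l-y_k^{l'}|\to\infty$ for $l\neq l'$. Each $\widetilde\Phi_l$ is continuous, with $|\widetilde\Phi_l|\geq1/2$ outside a ball. Moreover
\begin{eqnarray}
&&g_k^l\cdot u_k(\cdot+y_k^l)\rightharpoonup\widetilde u_l\quad\hbox{in }H^1_{loc}(\R^3),\label{eq:split1}\\
&&\sum_{l=1}^KJ(\widetilde u_l)\leq\liminf_{k\to\infty}J(u_k),\label{eq:split2}\\
&&\sum_{l=1}^K\mu(\widetilde u_l)=\mu(u_k)\quad\hbox{for large }k.\label{eq:split3}
\end{eqnarray}
\end{Prop}
\begin{proof}
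Let $Z_k:=\{x:|\Phi_k(x)|\leq1/2\}$. The functions $|\Phi_k|$ are H\"older continuous uniformly in $k$. So there is $\eps>0$ such that
$$\int_{B(x,1)}(1-|\Phi_k|^2)^2\geq\eps\quad\hbox{for all }x\in Z_k\hbox{ and all }k.$$
Hence the number of disjoint unit balls with centres in $Z_k$ is bounded independently of $k$. Since $Z_k$ is invariant under rotations, it stays at a bounded distance from the axis. It is therefore covered by a bounded number of balls of bounded radius centred on the axis.

Pass to a subsequence and merge the centres that stay at a bounded distance from one another. This gives $K$, $R$ and mutually diverging points $y_k^l$ with
$$Z_k\subset\bigcup_{l=1}^KB(y_k^l,R).$$

Lemma \ref{lem:gauge}, applied to $u_k(\cdot+y_k^l)$, gives \eqref{eq:split1} along a subsequence. The convergence is strong in $L^4_{loc}$, so $F$ and $D\Phi$ converge weakly in $L^2_{loc}$. Lower semicontinuity on large disjoint balls yields \eqref{eq:split2}.

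In these gauges $\nabla\Phi=D\Phi-A\times\Phi$ is bounded in $L^6_{loc}$. So the Higgs fields converge locally uniformly, and $|\widetilde\Phi_l|\geq1/2$ outside $B(0,R)$.

Remove from $\overline\Pi$ the $K$ half-discs of radius $R$ around the points $y_k^l$. For large $k$ the remaining set is simply connected and $\psi_k$ does not vanish on it. Thus $\psi_k$ has a continuous argument there, which is constant on each remaining segment of the axis. Hence $\pi\mu(u_k)$ is the sum of the increments of $\arg\psi_k$ along the $K$ half-circles. These increments belong to $\pi\Z$, are unchanged by $g_k^l$, and converge to $\pi\mu(\widetilde u_l)$. This proves \eqref{eq:split3}.
\end{proof}

\begin{Cor}\label{cor:min}
Let $m\neq0$. There are $K\geq1$ and solutions $\widetilde u_1,\dots,\widetilde u_K\in\cC$ of \eqref{eq} such that
$$\mu(\widetilde u_l)\neq0\hbox{ for all }l,\qquad\sum_{l=1}^K\mu(\widetilde u_l)=m,\qquad\sum_{l=1}^KJ(\widetilde u_l)\leq c_m.$$
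\end{Cor}
\begin{proof}
By Lemma \ref{lem:reg} there is a minimizing sequence in $\cM_m$ to which Proposition \ref{prop:profiles} applies. Fix $l$ and let $v_k:=g_k^l\cdot u_k(\cdot+y_k^l)\in\cM_m$. If $v$ is a smooth symmetric pair with compact support, then $v_k+v\in\cM_m$. Hence
$$J(v_k+v)-J(v_k)\geq c_m-J(v_k)\to0.$$
Adding $v$ changes $F$ and $D\Phi$ by compactly supported terms that contain no derivatives of $v_k$ and converge strongly in $L^2$. The potential term converges on the support of $v$. So the left hand side tends to $J(\widetilde u_l+v)-J(\widetilde u_l)$, which is thus nonnegative.

Consequently the first variation at $\widetilde u_l$ vanishes on symmetric test pairs. By averaging over $\cO(2)$, it vanishes on all test pairs. By Lemma \ref{lem:gauge} we may assume that $\widetilde u_l\in\cC$. It remains to discard the profiles with winding number $0$.
\end{proof}

\section{Proofs of Theorems \ref{Th1}, \ref{Th2} and \ref{Th3}}\label{sec:proofs}

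\subsection{Analysis of the profiles}
The term $\rho$ in \eqref{eq:density} is a quadratic form in $\eta$. Scaling $\eta$ therefore gives an identity with a definite sign.

\begin{Lem}\label{lem:virial}
Let $u\in\cC$ solve \eqref{eq} and let $w:=1-|\eta|^2$. Then $u\in\cP$ and
\begin{equation}\label{eq:virial}
-\dv\Big(\frac{\nabla w}{r}\Big)=\frac{2\rho}{r}\quad\hbox{in }\Pi.
\end{equation}
If $\mu(u)\neq0$, then $\rho\not\equiv0$ and $w\geq c\,r^2(1+|x|)^{-3}$ for some $c>0$.
\end{Lem}
\begin{proof}
For a real $f\in C_0^\infty(\Pi)$, the variation of $\eta$ in the direction $f\eta$ gives
$$\int_\Pi\Big(f\rho+\frac12\nabla f\cdot\nabla|\eta|^2\Big)\frac{dr\,dz}{r}=0,$$
which is \eqref{eq:virial}.

We regard functions of $(r,z)$ as functions on $\R^5=\R^4\times\R$, where $r$ is the radius in $\R^4$. Elements of $\cS$ are then smooth, and
$$\dv\big(r^{-1}\nabla(r^2v)\big)=r\,\Delta_{\R^5}v.$$
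Let $p:=(1-|\eta|)/r^2$. By \eqref{eq:smooth}, $p$ is continuous on $\R^5$ and smooth where $\eta\neq0$. On that set \eqref{eq:virial} gives
$$-r^2|\eta|\,\Delta_{\R^5}p=\rho-|\nabla|\eta||^2\geq0.$$
Since $|\eta|=1$ on the axis and $|\nabla|\eta||\leq r|F|/n$, we have
$$|p(r,z)|\leq\frac1{nr^2}\int_0^r|F(r',z)|\,r'\,dr'.$$
This tends to $0$ at infinity, because $F$ is bounded and tends to $0$. By the strong maximum principle $p$ cannot have a negative minimum. Hence $|\eta|\leq1$, and $u\in\cP$ by Lemma \ref{lem:gauge}.

Suppose that $\rho\equiv0$. Then $|\eta|\equiv1$, so $\eta$ has a continuous argument on $\overline\Pi$ that vanishes on the whole axis. Also $\psi$ is a real multiple of $\eta$. Therefore $\mu(u)=0$.

If $\mu(u)\neq0$, it follows that $w/r^2\in\cS$ is nonnegative, superharmonic in $\R^5$ and not identically zero. It is thus positive. Comparison with a multiple of $|x|^{-3}$ outside the unit ball completes the proof.
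\end{proof}

The remaining parts of a solution decay exponentially. For \eqref{eq} this is known from \cite[Chapter IV]{JT}. We give a short proof that also applies to the Weinberg--Salam model. Let
$$j:=\im(\bar\eta\,\nabla_a\eta),\qquad G:=|b|+|D\Phi|+(1-|\Phi|^2)+|j|/r.$$

\begin{Lem}\label{lem:decay}
If $u\in\cC$ solves \eqref{eq}, then $\int_{\R^3}e^{2\kappa|x|}G^2\,dx<\infty$ for some $\kappa>0$.
\end{Lem}
\begin{proof}
For $|x|\geq R_0$, with $R_0$ large, write $\psi=he^{i\Theta}$ with $h\geq1/2$. Put $q:=a+\nabla\Theta$ and $s+it:=e^{-i\Theta}\eta$. Then $\cE(u)=M^2+n^2r^{-2}|\nabla s-tq|^2$, where
$$M^2:=b^2+|\nabla h|^2+h^2|q|^2+\frac\lambda4(1-h^2)^2+\frac{n^2}{r^2}\big(|\nabla t+sq|^2+h^2t^2\big).$$
Let $f=f(|x|)\geq0$ be smooth with compact support in $\{|x|>R_0\}$. Vary $(h,q,t)$ in the direction $f\cdot(h-1,q,t)$ and keep $s$ fixed.

The first variation vanishes. Indeed, the Euler--Lagrange equations hold in $\Pi$, and the boundary terms on a line $r=\mathrm{const}$ are bounded by
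$$Cf\big(r|b||q|+r|\nabla h||h-1|+r^{-1}|t||\nabla t+sq|\big)\leq CrfM^2.$$
They tend to $0$ with $r$, since $M$ is bounded.

One half of the variation of $\cE(u)$ equals
\begin{eqnarray*}
&&f\Big(b^2+|\nabla h|^2+h(2h-1)\Big(|q|^2+\frac{n^2t^2}{r^2}\Big)+\frac\lambda2h(1+h)(1-h)^2+\frac{n^2}{r^2}|\nabla t+sq|^2\Big)\\
&&-\frac{2n^2}{r^2}f\,t\,q\cdot(\nabla s-tq)\\
&&+\,b\,(q_z\partial_rf-q_r\partial_zf)+(h-1)\nabla h\cdot\nabla f+\frac{n^2}{r^2}\,t\,(\nabla t+sq)\cdot\nabla f.
\end{eqnarray*}
The first line is $(1+o(1))fM^2$ as $|x|\to\infty$. The second is bounded by $Cf|F|M^2=o(1)fM^2$, and the third by $C|\nabla f|M^2$. After increasing $R_0$ we get
$$\int_{\R^3}fM^2\,dx\leq C\int_{\R^3}|\nabla f|M^2\,dx.$$
As $M\in L^2$, this extends to a function $f$ equal to $0$ for $|x|\leq R$ and to $1$ for $|x|\geq R+1$, where $R>R_0$. Thus $Y(R):=\int_{|x|>R}M^2\,dx$ satisfies
$$Y(R+1)\leq C\big(Y(R)-Y(R+1)\big),$$
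and so it decays exponentially.

Since $j=s(\nabla t+sq)-t(\nabla s-tq)$, $|s|\leq1$ and $F$ is bounded, we have $G\leq C(1+r)M$ for $|x|\geq R_0$. For $|x|\leq R_0$ the function $G$ is bounded.
\end{proof}

\subsection{Attraction of the profiles}

\begin{Prop}\label{prop:bind}
Let $u_1,u_2\in\cC$ be solutions of \eqref{eq} with nonzero winding numbers. There is $c>0$ such that for all large $R$
$$J(u_1*u_2^R)\leq J(u_1)+J(u_2)-cR^{-3}.$$
\end{Prop}
\begin{proof}
In this proof the index $2$ refers to the translate $u_2^R$, and $(a,\eta,\psi)=u_1*u_2^R$. Since $\bar\eta_l\nabla_{a_l}\eta_l=-\frac12\nabla w_l+ij_l$, the product rule gives
\begin{equation}\label{eq:prod}
|\nabla_a\eta|^2=|\eta_2|^2|\nabla_{a_1}\eta_1|^2+|\eta_1|^2|\nabla_{a_2}\eta_2|^2+\frac12\nabla|\eta_1|^2\cdot\nabla|\eta_2|^2+2j_1\cdot j_2.
\end{equation}
Also $|\eta\times\psi|\leq|\eta_2||\eta_1\times\psi_1|+|\eta_1||\eta_2\times\psi_2|$, and $n|\eta_l\times\psi_l|/r\leq|D\Phi_l|\leq G_l$. The other terms of \eqref{eq:density} are estimated as in Lemma \ref{lem:product}. We obtain
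\begin{equation}\label{eq:pointwise}
\cE(u_1*u_2^R)\leq\cE(u_1)+\cE(u_2^R)+\frac{n^2}{r^2}\Big(\frac12\nabla w_1\cdot\nabla w_2-w_2\rho_1-w_1\rho_2\Big)+CG_1G_2.
\end{equation}
Since $|x|+|x-R\be_3|\geq R$, Lemma \ref{lem:decay} and the Cauchy--Schwarz inequality give
$$\int_{\R^3}G_1G_2\,dx\leq Ce^{-\kappa R}$$
for some $\kappa>0$.

Next, $w_l=O(r^2)$ near the axis and $|\nabla w_l|^2\leq4\rho_l$. By the Hardy inequality,
$$\int_\Pi\frac{w_l^2}{r^3}\,dr\,dz\leq\int_\Pi\frac{|\nabla w_l|^2}{r}\,dr\,dz<\infty.$$
Multiply \eqref{eq:virial} for $u_1$ by $\zeta(|x|/L)w_2$, where $\zeta$ equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$, and integrate by parts. There is no boundary term on the axis. The gradient of the cut-off function is at most $C/r$ and is supported in $|x|\geq L$. So by the last estimate its contribution tends to $0$ as $L\to\infty$. Exchanging the two indices as well, we find
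$$\frac12\int_\Pi\nabla w_1\cdot\nabla w_2\,\frac{dr\,dz}r=\int_\Pi w_2\rho_1\,\frac{dr\,dz}r=\int_\Pi w_1\rho_2\,\frac{dr\,dz}r=:I(R).$$
Integration of \eqref{eq:pointwise} now yields
$$J(u_1*u_2^R)\leq J(u_1)+J(u_2)-\pi n^2I(R)+Ce^{-\kappa R}.$$
By Lemma \ref{lem:virial}, $\rho_1>0$ on some fixed closed disc in $\Pi$, and $w_2\geq cR^{-3}$ on that disc for large $R$. As $w_2\rho_1\geq0$ everywhere, $I(R)\geq c'R^{-3}$ with $c'>0$. The proposition follows.
\end{proof}

\subsection{Solutions of the Yang--Mills--Higgs equations}

\begin{proof}[Proof of Theorem \ref{Th2}]
Let $\widetilde u_1,\dots,\widetilde u_K$ be given by Corollary \ref{cor:min}. They lie in $\cP$ by Lemma \ref{lem:virial}.

Suppose that $K\geq2$. By Proposition \ref{prop:bind} there is $R$ such that $J(\widetilde u_1*\widetilde u_2^R)<J(\widetilde u_1)+J(\widetilde u_2)$. Multiply this pair successively by distant translates of $\widetilde u_3,\dots,\widetilde u_K$. By Lemma \ref{lem:product}(b) we obtain $v\in\cM_m$ with
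$$J(v)<\sum_{l=1}^KJ(\widetilde u_l)\leq c_m,$$
which is impossible. Hence $K=1$, and $\widetilde u_1\in\cM_m$ is a solution with $J(\widetilde u_1)=c_m$. Its monopole number is given by Lemma \ref{lem:product}(a).

The inequality in \eqref{eq:levels} follows from Proposition \ref{prop:bind} applied to minimizers in $\cM_m$ and $\cM_{m'}$.

Suppose finally that $c_{m_k}$ is bounded for some $m_k\to\infty$. By Lemma \ref{lem:reg} there are $u_k\in\cM_{m_k}$ satisfying the assumptions of Proposition \ref{prop:profiles}. By \eqref{eq:split3}, $m_k$ is eventually constant along a subsequence, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th1}]
If $N\neq0$, apply Theorem \ref{Th2} with $n=|N|$ and all odd $m$. Replace $\Phi$ by $-\Phi$ where necessary. This preserves \eqref{eq} and $J$ and reverses the monopole number. If $N=0$, take $n=1$ and all even $m$.
\end{proof}

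\subsection{Solutions of the Weinberg--Salam equations}\label{sec:EW}

\begin{proof}[Proof of Theorem \ref{Th3}]
We derive the reduced energy and then check each step that depends on the model. Recall that $\alpha,\beta>0$ and $\alpha+\beta=1$.

{\em Step 1. Reduction.} On the half-plane $\vp=0$ the field $\Phi$ is real, and $A_r,A_z$ are real skew matrices. Moreover $A_\vp+in\,\mathrm{diag}(0,1)=iS$ for a real symmetric matrix $S$. Now identify $\R^2$ with $\C$. Then $\Phi$ becomes $\psi$, $(A_r,A_z)$ becomes the multiplication by $ia$, and
$$Sy=\frac n2(\omega y-\eta\bar y),\qquad y\in\C,$$
for a real function $\omega$ and a complex function $\eta$. The components $F_{r\vp}$ and $F_{z\vp}$ correspond to the covariant derivatives of $S$, and $|D_\vp\Phi|=|S\psi|$. Writing $\nabla_{2a}=\nabla+2ia$ and $\ell:=\omega\psi-\eta\bar\psi$, we get
\begin{eqnarray*}
\cE(u)&=&\alpha b^2+|\nabla_a\psi|^2+\frac\lambda4(1-|\psi|^2)^2+\frac{n^2}{4r^2}\rho,\\
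\rho&:=&\alpha|\nabla_{2a}\eta|^2+\beta|\nabla\omega|^2+|\ell|^2.
\end{eqnarray*}
The lower left entry of $A$ is $e^{in\vp}(a_r\,dr+a_z\,dz-\frac{in}2\im\eta\,d\vp)$. So smoothness is expressed by \eqref{eq:smooth}, with $ra_r+\frac n2\im\eta$ in the last condition, together with $\omega-1\in r^2\cS$.

We add $|\omega|\leq1$ to the definition of $\cP$, and we let $\omega=\omega_1\omega_2$ in the product. For the product we have
\begin{equation}\label{eq:ell}
\ell=\omega_2\psi_2\,\ell_1+\eta_1\bar\psi_1\,\ell_2,
\end{equation}
so Lemma \ref{lem:product}(b) holds with the same proof. To see that $\cM_m\neq\emptyset$, use $\psi=e^{i\Theta}$, $a=-\nabla\Theta$, $\eta=e^{2i\Theta}$ and $\omega=1$ in the proof of Lemma \ref{lem:product}(a).

{\em Step 2. Gauges and profiles.} Replace $\be_2$ by $T_{R_\vp}\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)T_{R_\vp}^{-1}$. Admissible maps then act by
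$$(a,\eta,\omega,\psi)\mapsto(a-\nabla\chi,\,e^{2i\chi}\eta,\,\omega,\,e^{i\chi}\psi).$$
The map $g_j$ in the proof of Lemma \ref{lem:gauge} is now real on the half-plane and diagonal on the axis, and it equals $I$ at $p_j$. So it has again the form $\exp(\chi_j\be_2)$ with $\chi_j=0$ on the axis.

The rest of that proof and all of Section \ref{sec:profiles} use only Uhlenbeck's theorem, the Kato inequality, the cubic structure of the equations and the reality of $\psi$ on the axis. They apply unchanged.

{\em Step 3. The scaling identity.} Let $u\in\cC$ be a solution. The equations for $\eta$ and $\omega$ are
$$\alpha r\,\nabla_{2a}\cdot\Big(\frac{\nabla_{2a}\eta}r\Big)=|\psi|^2\eta-\omega\psi^2,\qquad \beta r\dv\Big(\frac{\nabla\omega}r\Big)=|\psi|^2\omega-\re(\eta\bar\psi^2).$$
The functions $p:=(1-|\eta|)/r^2$ and $p_0:=(1-|\omega|)/r^2$ are continuous on $\R^5$ and tend to $0$ at infinity, as in Lemma \ref{lem:virial}. Where $\eta\neq0$, respectively $\omega\neq0$, they satisfy
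$$-\alpha\Delta_{\R^5}p\geq|\psi|^2(p_0-p),\qquad-\beta\Delta_{\R^5}p_0\geq|\psi|^2(p-p_0).$$
Suppose that $\min\{p,p_0\}$ has a negative minimum $-\eps$, attained by $p$, say. Near every point where $p=-\eps$, the nonnegative function $p+\eps$ is a supersolution of $-\alpha\Delta_{\R^5}+|\psi|^2$. The strong maximum principle gives $p\equiv-\eps$, which is absurd. The same holds for $p_0$. Hence $u\in\cP$.

Since $\rho$ is a quadratic form in $(\eta,\omega)$, scaling both functions gives \eqref{eq:virial} with
$$w:=1-\alpha|\eta|^2-\beta\omega^2.$$
If $\rho\equiv0$, then $|\eta|\equiv1$, $\omega\equiv1$, and $\eta=\psi/\bar\psi$ far out, so $\mu(u)=0$. Thus all of Lemma \ref{lem:virial} holds. We also have $|\nabla w|^2\leq4\rho$.

{\em Step 4. Decay.} Far out define $h$, $\Theta$ and $q$ as in Lemma \ref{lem:decay}, and put
$$s+it:=e^{-2i\Theta}\eta,\qquad Z:=s-\omega,\qquad V:=\alpha s+\beta\omega.$$
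Then $s=V+\beta Z$ and
$$\rho=|\nabla V-2\alpha tq|^2+\alpha\beta|\nabla Z-2tq|^2+\alpha|\nabla t+2sq|^2+h^2(Z^2+t^2).$$
Let $M^2:=\cE(u)-\frac{n^2}{4r^2}|\nabla V-2\alpha tq|^2$. Vary $(h,q,t,Z)$ in the direction $f\cdot(h-1,q,t,Z)$ and keep $V$ fixed. The variations of the three vectors in $\rho$ are, in order,
$$-4\alpha ftq,\qquad f(\nabla Z-2tq)+Z\nabla f-2ftq,\qquad f(\nabla t+2sq)+t\nabla f+2\beta fZq.$$
So one half of the variation of $\cE(u)$ is at least
$$\big(1-C(|h-1|+|q|+|F|)\big)fM^2-C|\nabla f|M^2.$$
The boundary terms on the axis vanish as before, and $|q|\leq2|D\Phi|\to0$. Hence $\int_{|x|>R}M^2\,dx$ decays exponentially.

Put $d:=\omega^2-|\eta|^2$, $j:=\im(\bar\eta\,\nabla_{2a}\eta)$ and $H:=|\nabla_{2a}\eta|^2-|\nabla\omega|^2$. Far out, with $U:=\nabla s-2tq$, we have $U-\nabla\omega=\nabla Z-2tq$ and
\begin{eqnarray*}
d&=&-Z(s+\omega)-t^2,\\
\nabla d&=&-2s(U-\nabla\omega)-2Z\nabla\omega-2t(\nabla t+2sq),\\
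j&=&s(\nabla t+2sq)-tU,\\
H&=&(U-\nabla\omega)\cdot(U+\nabla\omega)+|\nabla t+2sq|^2.
\end{eqnarray*}
Since $|U|+|\nabla\omega|\leq Cr$, the function
$$G:=|b|+|D\Phi|+(1-|\Phi|^2)+|d|+\frac{|j|+|\nabla d|}r+\frac{|H|}{r^2}$$
is at most $C(1+r)M$ far out. It is also bounded on $\R^3$. So Lemma \ref{lem:decay} holds for this $G$.

{\em Step 5. Attraction.} Apply \eqref{eq:prod} to $\eta_1\eta_2$, with $2a$ in place of $a$, and to $\omega_1\omega_2$. Using $|\eta|^2=1-w-\beta d$ and $\omega^2=1-w+\alpha d$, we obtain for the product
\begin{eqnarray*}
\alpha|\nabla_{2a}\eta|^2+\beta|\nabla\omega|^2&=&(1-w_2)(\rho_1-|\ell_1|^2)+(1-w_1)(\rho_2-|\ell_2|^2)+\frac12\nabla w_1\cdot\nabla w_2\\
&&-\,\alpha\beta(d_2H_1+d_1H_2)+\frac{\alpha\beta}2\nabla d_1\cdot\nabla d_2+2\alpha j_1\cdot j_2.
\end{eqnarray*}
By \eqref{eq:ell},
$$|\ell|^2\leq(1-w_2+|d_2|)|\ell_1|^2+(1-w_1+|d_1|)|\ell_2|^2+2|\ell_1||\ell_2|.$$
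Moreover $|\ell_l|/r\leq C|D\Phi_l|$, which is bounded and at most $CG_l$. Hence \eqref{eq:pointwise} holds with $n^2/4$ in place of $n^2$. The remaining parts of the proofs of Proposition \ref{prop:bind} and Theorem \ref{Th2} apply word for word. Solutions with different energies are not gauge equivalent, so the proof is complete.
\end{proof}

\end{document}
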